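\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\F{{\mathbb F}}
\def\GL{{\rm GL}}\def\Aut{{\rm Aut}}\def\ct{{\rm ct}}
\def\OO{{\mathcal O}}\def\NN{{\mathcal N}}\def\KK{{\mathcal K}}
\def\MM{{\mathcal M}}\def\CC{{\mathcal C}}\def\LL{{\mathcal L}}\def\PP{{\mathcal P}}
\def\bN{{\mathbf N}}\def\la{\lessapprox}
\def\Re{{\rm Re}\,}\def\Im{{\rm Im}\,}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{On the Davenport--Heilbronn theorem and its smoothed error term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Write $N_3^\pm(X)$ for the number of isomorphism classes of cubic fields $K$ whose discriminant $D_K$ satisfies $0<\pm D_K<X$. Its leading term was found by Davenport and Heilbronn~\cite{DH}. A second term was conjectured by Roberts~\cite{Rob}, and was established independently by Bhargava, Shankar, and Tsimerman~\cite{BST} and by Taniguchi and Thorne~\cite{TT}:

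\begin{theorem}[Bhargava--Shankar--Tsimerman, Taniguchi--Thorne]\label{old}
Let
\[
c_1^+=\frac1{12\zeta(3)},\quad c_1^-=3c_1^+,\quad
c_2^+=\frac{4\zeta(1/3)}{5\Gamma(2/3)^3\zeta(5/3)},\quad c_2^-=\sqrt3\,c_2^+.
\]
Then $N_3^\pm(X)=c_1^\pm X+c_2^\pm X^{5/6}+O_\epsilon(X^{\theta+\epsilon})$ for some $\theta<5/6$.
\end{theorem}

The values of $\theta$ in \cite{BST} and \cite{TT} were $13/16$ and $7/9$. Bhargava, Taniguchi, and Thorne~\cite{BTT} then reached $2/3$, and Ahlquist~\cite{Ahl} has recently gone slightly below $2/3$. He also shows that a zero-free half-plane $\Re s>1-\vartheta$ for the zeta functions of quadratic and cubic fields gives $\theta=2/3-\vartheta/(18+15\vartheta)$. This equals $11/17$ under the Generalized Riemann Hypothesis (GRH). The tables in \cite{Rob} point to an error of size about $X^{1/2}$.

The error has two sources: the sharp cutoff at $X$, and the sieve from cubic orders to maximal orders. A smooth weight removes the first but not the second. For the smoothed count, Shankar, S\"odergren, and Templier~\cite{SST} obtained the exponent $2/3$, and Ahlquist~\cite{Ahl} obtained $1/2$ under GRH. Our aim is to cover most of the distance between these exponents with no hypothesis. Let $\widetilde W(s)=\int_0^\infty W(x)x^{s-1}dx$.

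\begin{theorem}\label{main}
Let $W$ be a smooth, compactly supported function on $(0,\infty)$. Then
\[
\sum_{\pm D_K>0}W\Bigl(\frac{|D_K|}X\Bigr)=c_1^\pm\,\widetilde W(1)X+\frac56\,c_2^\pm\,\widetilde W(5/6)X^{5/6}+O_{W,\epsilon}(X^{53/99+\epsilon}),
\]
where $K$ runs over isomorphism classes of cubic fields.
\end{theorem}

\begin{theorem}\label{cont}
The Dirichlet series $\sum_{\pm D_K>0}|D_K|^{-s}$ continue holomorphically to $\Re s>53/99$, except for simple poles at $1$ and $5/6$.
\end{theorem}

Here $53/99=1/2+7/198=0.5353\ldots$. For comparison, treating each field separately by means of a zero-free half-plane leads to the exponent $(2-\vartheta)/3$. The half-planes announced recently (see \cite{Liu}) have $\vartheta$ near $1/8$, whereas Theorem~\ref{main} corresponds to $\vartheta=13/33$. We use no zero-free region.

The proof allows local conditions. Let $\Sigma$ be the set of cubic fields whose completions at finitely many places lie in prescribed sets of \'etale algebras. Let $c_1(\Sigma)$ and $c_2(\Sigma)$ be the coefficients of $X$ and $X^{5/6}$ in the count of these fields given by \cite[Theorem~7]{BST}.

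\begin{theorem}\label{local}
With $W$ as above,
\[
\sum_{K\in\Sigma}W\Bigl(\frac{|D_K|}X\Bigr)=c_1(\Sigma)\widetilde W(1)X+\frac56\,c_2(\Sigma)\widetilde W(5/6)X^{5/6}+O_{\Sigma,W,\epsilon}(X^{53/99+\epsilon}).
\]
\end{theorem}

We also obtain the exponent $1/2$ from a hypothesis weaker than GRH. Put $L(s,\rho_K)=\zeta_K(s)/\zeta(s)$.

\begin{theorem}\label{lind}
Assume the Lindel\"of bound $L(\frac12+it,\rho_K)\ll_\epsilon(|D_K|(1+|t|))^\epsilon$ for all cubic fields $K$. Then Theorems~\ref{main}--\ref{local} hold with $1/2$ in place of $53/99$.
\end{theorem}

The argument has four parts. First, in Sections 2 and 3, we express the error through partial sums of $1/L(s,\rho_K)$. The connection comes from the discriminant-reducing identity of \cite[\S9.1]{BST}. It was found by Ahlquist~\cite{Ahl}, who also saw that the same sums reappear after applying Shintani's functional equation. We use a self-dual summation formula of Ohno--Nakagawa type~\cite{Ohno,Nak}, proved by the method of O'Dorney~\cite{OD}.

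Second, after some preparation in Section 4, we bound in Section 5 the number of fields at which a Dirichlet polynomial is large. Rankin--Selberg convolutions were used for this purpose by Duke and Kowalski~\cite{DK}, and the positivity of their coefficients by Thorner and Zaman~\cite{TZ} and Pascadi and Thorner~\cite{PT}. In the spirit of Jutila~\cite{Jut} and Heath-Brown~\cite{HB79}, we feed the dual sum back into the estimate. The recursion closes because the large polynomial itself serves as an amplifier.

Third, in Section 6, we bound mean squares of products of arbitrarily many such polynomials over cubic fields. The summation formula passes from large discriminants to small ones, and subrings of prime index pass back. This recursion is modeled on those of Heath-Brown~\cite{HB95} and Li~\cite{Li} for quadratic twists. A remainder involving fields of smaller discriminant also occurs in the first moment computation of \cite{SST}.

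Finally, in Section 7, we factor the M\"obius function by Heath-Brown's identity~\cite{HB82} and combine the two estimates.

\vspace{.1in}\noindent{\bf Remark 1.}
One would like the exponent $1/2$ unconditionally. No smaller exponent can hold both with and without the cyclic fields, whose number has order $X^{1/2}$ by \cite{Cohn}. We do not reach $1/2$. The case that limits our argument is a product of three polynomials of length $X^{1/9}$, summed over fields of discriminant about $X^{1/3}$. We make no claim about the sharp cutoff in Theorem~\ref{old}, or about $3$-torsion in class groups.

\vspace{.1in}\noindent{\bf Remark 2.}
A reader willing to accept (\ref{sieve}), (\ref{index}), and Proposition~\ref{sumf} needs only the notation of Sections 2 and 3.

\section{Cubic orders and their local generating series}

Fix a finite set $S$ of primes containing $2$ and $3$. Let $\NN$ be the set of squarefree positive integers with no prime factor in $S$.

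Let $R$ be a cubic ring of discriminant $D_R\neq0$, let $f$ be a corresponding binary cubic form, and let $\ct(R)$ be the content of $f$. Let $\omega_p(f)$ be the number of zeros of $f$ in ${\mathbb P}^1(\F_p)$, and set
\[
\lambda_R(p)=\omega_p(f)-1.
\]
Thus $\lambda_R(p)=p$ if $p\mid\ct(R)$, and $-1\le\lambda_R(p)\le2$ otherwise. Set $\tau_R(p)=1$ if $f$ is congruent modulo $p$ to a multiple, possibly zero, of the cube of a linear form, and $\tau_R(p)=0$ otherwise. We extend both functions multiplicatively to $\NN$.

For an \'etale cubic $\Q_p$-algebra $K$, let $\eta$, $\eta^\lambda$, and $\eta^\tau$ be the sums of $u^{v_p[\OO_K:R]}$ over all orders $R\subset\OO_K$, with the weights $1$, $\lambda_R(p)$, and $\tau_R(p)$ respectively.

\begin{lemma}\label{tab}
We have
\begin{equation}\label{sieve}
(1-u)(\eta-u\eta^\lambda)=1.
\end{equation}
With $\lambda=\lambda_{\OO_K}(p)$, the three series multiplied by $(1-u)(1-pu^3)$ are as follows:
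\[
\begin{array}{|c|c|c|c|}\hline
K&\eta&\eta^\lambda&\eta^\tau\\\hline
\mbox{\rm unramified}&1+\lambda u+u^2&\lambda+u+pu^2&u^2+pu^3+\lambda pu^4\\
(1^21)&1+u&1+pu^2&u+pu^3\\
(1^3)&1&pu^2&1\\\hline
\end{array}
\]
\end{lemma}

\begin{proof}
By Datskovsky and Wright~\cite{DW}, the series $\eta$ at $u=p^{-w}$ is the Euler factor of $\zeta(2w)\zeta(3w-1)\zeta_K(w)/\zeta_K(2w)$. This gives the first column.

Next we count pairs of orders $R\subset R'$ of index $p$, as in \cite[\S9.1]{BST}. An order with form $f$ has $\omega_p(f)$ subrings of index $p$. A primitive nonmaximal order has one overring of index $p$, and an order with form $pf$ has $\omega_p(f)$ of them. Hence
\[
u(\eta+\eta^\lambda)=(\eta-1-u^2\eta)+u^2(\eta+\eta^\lambda).
\]
This is (\ref{sieve}), and it gives the second column.

Lastly, $\tau_R(p)=0$ exactly when $R$ is \'etale or is the product of $\Z_p$ and a quadratic order. So $\eta-\eta^\tau$ equals $(1+\lambda u)/(1-u)$, $1/(1-u)$, and $0$ in the three cases.
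\end{proof}

An order of content $c$ has the form $\Z+cR'$, and has index $c^2$ in $R'$. Also $\eta=1+O(1/p)$ at $u=1/p$. Therefore, uniformly over cubic fields $K$,
\begin{equation}\label{index}
\sum_{R\subset\OO_K,\ [\OO_K:R]\le x}\frac{\ct(R)}{[\OO_K:R]}\ll(\log2x)^{O(1)}.
\end{equation}

From now on, $\sum_R$ denotes a sum over isomorphism classes of orders in cubic \emph{fields}, with the weight $1/|\Aut(R)|$. Equivalently, it is $\sum_K|\Aut(K)|^{-1}\sum_{R\subset\OO_K}$.

\section{A summation formula}

Let $\phi=\prod_{p\in S}\phi_p$, where each $\phi_p$ is a $\GL_2(\Z_p)$-invariant function of binary cubic forms that is defined modulo a power of $p$. Let $W$ be smooth and compactly supported on $\R\setminus\{0\}$. For $n\in\NN$ and $Y>0$, put
\[
\CC(n;Y)=\sum_R\phi(R)\lambda_R(n)W(D_R/Y).
\]
Constants in this section may depend on $\phi$, $W$, and a small $\epsilon>0$.

\begin{proposition}\label{sumf}
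There are constants $C_1,C_2$ such that
\begin{align*}
\CC(n;Y)=C_1\frac Yn+C_2\frac{Y^{5/6}}{n^{1/3}}
&+\sum_R\lambda_R(n)\frac{Y^{1/2}}{|D_R|^{1/2}}\Psi_R\Bigl(\frac{Y|D_R|}{n^2}\Bigr)\\
&+O\bigl(Y^{1/2}(Y+Y^{-1})^\epsilon\LL(n)\bigr),
\end{align*}
where $\sum_{n\le x}\LL(n)\ll x^{1+4\epsilon}$. The functions $\Psi_R$ do not depend on $n$ or $Y$, and they belong to a finite set. Each is $O_A(x^{-A})$ for every $A\geq0$, and has the form $\int_\R\psi(t)x^{it}dt$ with $\psi$ rapidly decreasing.
\end{proposition}

\subsection{The functional equation and reflection}

For a $\GL_2(\Z/q\Z)$-invariant function $\Phi$ on forms modulo $q$, let $\xi^\pm(s,\Phi)$ be the sum of $\Phi(R)|\Aut(R)|^{-1}|D_R|^{-s}$ over all cubic rings with $\pm D_R>0$, reducible or not. Let $\xi$ be the column vector with entries $\xi^+,\xi^-$. For forms $f=(a,b,c,d)$ and $f'=(a',b',c',d')$, put $[f,f']=ad'-bc'/3+cb'/3-da'$. Define
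\[
\widehat\Phi(f')=q^{-4}\sum_{f\bmod q}\Phi(f)e^{2\pi i[f,f']/q}
\]
if $3$ divides $b'$ and $c'$, and $\widehat\Phi(f')=0$ otherwise.

We use the following facts, due to Shintani~\cite{Shi}, Datskovsky--Wright, and F.~Sato; see \cite{TT2}, \cite[\S2]{BTT}, or \cite[\S5.1]{SST}. The functions $\xi^\pm(s,\Phi)$ are holomorphic apart from at most simple poles at $1$ and $5/6$, and they grow polynomially in vertical strips. If $\Phi$ is a product of local functions, the residue at $5/6$ is a constant times the product of their second order densities. Finally,
\begin{equation}\label{fe}
\xi(1-s,\Phi)=q^{4s}G(s)\,\xi(s,\widehat\Phi),
\end{equation}
where
\[
G(s)=\frac{3^{6s-2}}{2\pi^{4s}}\Gamma(s)^2\Gamma(s-\tfrac16)\Gamma(s+\tfrac16)
\begin{pmatrix}\sin2\pi s&\sin\pi s\\3\sin\pi s&\sin2\pi s\end{pmatrix}.
\]
Note that $G$ is holomorphic for $\Re s>1/6$ and that $G(1)=0$.

For an \'etale cubic $\Q$-algebra $K$, let $Z_K(s,n)$ be the sum of $\lambda_R(n)|D_R|^{-s}$ over those orders $R\subset\OO_K$ that are maximal at all primes of $S$. Call a function $g(K,s)$ \emph{admissible} if it depends on $K$ only through its completions at $S\cup\{\infty\}$, and is holomorphic and bounded in each closed vertical strip in $\Re s>1/6$.

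\begin{lemma}\label{refl}
Let $\Phi(R)=\phi(R)\lambda_R(n)$. Each entry of $\xi(s,\Phi)$ and of $n^{1+2s}\xi(s,\widehat\Phi)$ has the form
\begin{equation}\label{shape}
\sum_K\frac{g(K,s)}{|\Aut(K)|}Z_K(s,n),
\end{equation}
where $K$ runs over \'etale cubic algebras, and $g$ is admissible and independent of $n$.
\end{lemma}

\begin{proof}
For $\xi(s,\Phi)$ this follows from Lemma~\ref{tab}, since $\eta$ converges at $u=p^{-2s}$ when $\Re s>1/6$.

For $p\notin S$, the forms modulo $p$ that vanish at a given point make up a hyperplane. Its annihilator is spanned by the cube of the linear form vanishing at that point. Summing over the $p+1$ points shows that the transform of $\lambda_R(p)$ is $\tau_R(p)/p$. Thus $\widehat\Phi(R)=n^{-1}\widehat\phi(R)\tau_R(n)$.

We now group the algebras by the class $d\in\Q^\times/\Q^{\times2}$ of their discriminant. Let $M_d$ be $\Z/3\Z$ twisted by the quadratic character of $d$; its Tate dual is $M_{-3d}$. Locally and globally, the algebras with this discriminant correspond to the classes in $H^1(M_d)$ up to sign. Globally, the weight $1/|\Aut(K)|$ corresponds to the weight $1/(2|H^0(\Q,M_d)|)$ on each class. Poitou--Tate duality gives the Poisson formula (see \cite[\S2]{OD})
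\[
\frac1{|H^0(\Q,M_d)|}\sum_{\alpha\in H^1(\Q,M_d)}\prod_vg_v(\alpha)
=\frac1{|H^0(\Q,M_{-3d})|}\sum_{\beta\in H^1(\Q,M_{-3d})}\prod_vg_v^\vee(\beta).
\]
Here almost every $g_v$ is the indicator function $1_{\rm un}$ of the unramified classes, and
\[
g_v^\vee(\beta)=|H^0(\Q_v,M_d)|^{-1}\sum_\alpha g_v(\alpha)\langle\alpha,\beta\rangle,
\]
with the local Tate pairing. We apply this to each Dirichlet coefficient of $n\xi(s,\widehat\Phi)$. In effect, $g_p$ is the sum of $p^{-sv_p(D_R)}$ over local orders, with the weight $\widehat\phi_p$ if $p\in S$ and the weight $\tau_R(p)$ if $p\mid n$. The transforms at $S\cup\{\infty\}$ supply an admissible factor.

Let $p\notin S$ and $u=p^{-2s}$. If $d$ is ramified at $p$, then the local $H^0$ and $H^1$ vanish, the algebra has type $(1^21)$, and $\eta^\tau=u\eta^\lambda$. Otherwise the ramified classes have type $(1^3)$ and discriminant exponent $2$, and
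\[
\lambda=|H^0(\Q_p,M_d)|\,1_{\{0\}}-1_{\rm un}.
\]
The transform therefore fixes $1_{\rm un}$ and interchanges $\lambda$ with $1_{\rm ram}=1-1_{\rm un}$. Apart from the common denominator in Lemma~\ref{tab}, we have
\[
g_p=\begin{cases}(1+u^2)1_{\rm un}+u\lambda+u1_{\rm ram}&\text{if }p\nmid n,\\
(u^2+pu^3)1_{\rm un}+pu^4\lambda+u1_{\rm ram}&\text{if }p\mid n.\end{cases}
\]
The first function is its own transform. The transform of the second is
\[
u\bigl(\lambda+(u+pu^2)1_{\rm un}+pu^31_{\rm ram}\bigr),
\]
which is $u$ times the local series weighted by $\lambda_R(p)$. The factors $u$ multiply to $n^{-2s}$.
\end{proof}

\subsection{The reducible algebras}

\begin{lemma}\label{red}
Let $\Xi(s,n)$ be the part of {\rm(\ref{shape})} in which $K$ is not a field. Let $h(s)$ be holomorphic and rapidly decreasing in $1/2\le\Re s\le2$. Then, for $y>0$,
\[
\frac1{2\pi i}\int_{(2)}h(s)\Xi(s,n)y^sds=h(1)r(n)y+O(y^{1/2+\epsilon}\LL_0(n)),
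\]
where $r(n)$ is independent of $y$ and $\sum_{n\le x}\LL_0(n)\ll x^{1+2\epsilon}$.
\end{lemma}

\begin{proof}
Let $\sigma=\Re s\ge1/2+\epsilon$. A single algebra contributes $O(n^\epsilon)$ to $\Xi$, so we may give $\Q^3$ the same weight as the other reducible algebras. Write $K=\Q\times\Q[x]/(x^2-d_0e)$, where $d_0$ is a signed product of distinct primes of $S$ and $e\in\NN$. The completions at $S\cup\{\infty\}$ are determined by $d_0$ and by the values at $e$ of finitely many real characters $\psi$ ramified only in $S$.

Put $\chi=(\frac{d_0e}p)$. The entries of Lemma~\ref{tab} that occur in $Z_K(s,n)$ are
\[
1+u+\chi^2u^2+\chi u\quad(p\nmid n),\qquad 1+pu^2+\chi^2u+\chi\quad(p\mid n).
\]
Expand their product according to the product $k$ of the primes at which the last term is chosen. For fixed $d_0,\psi,k$, the sum over $e$ is an Euler product with factors $1+\psi(p)(\frac pk)p^{-s}+O(p^{-2\sigma})$. So $\Xi$ is a finite sum of series
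\[
\sum_{k\in\NN}\Bigl(\frac{(k,n)}k\Bigr)^{2s}L\bigl(s,\psi(\tfrac\cdot k)\bigr)E_{k,n}(s),
\]
with $E_{k,n}$ holomorphic and uniformly bounded for $1/2+\epsilon\le\sigma\le2$.

Move each term to $\sigma=1/2+\epsilon$. Only $k=1$ can give a pole. Writing $d(k)$ for the divisor function, we have $\sum_{n\le x}(k,n)^{2\sigma}\le d(k)x^{2\sigma}$. By \cite[Theorem 2]{HB95}, the sum of $|L(s,\chi)|^4$ over real primitive characters of conductor at most $x$ is $O_{\epsilon'}((x|s|)^{1+\epsilon'})$ for every $\epsilon'>0$. Hence $\sum_kd(k)k^{-2\sigma}|L(s,\psi(\frac\cdot k))|\ll|s|$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{sumf}}

Let $m$ be a modulus for $\phi$, and let $\mathbf w(s)$ be the row vector of Mellin transforms of $W(x)$ and $W(-x)$. The analogue of $\CC(n;Y)$ for all cubic rings is $\frac1{2\pi i}\int_{(2)}\mathbf w(s)\xi(s,\Phi)Y^sds$. Its reducible part is given by Lemma~\ref{red}.

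Move the full integral to $\Re s=-1$, and apply (\ref{fe}) and Lemma~\ref{refl}. We obtain multiples of $Y$ and $Y^{5/6}$, together with two integrals of the form
\[
\frac Yn\cdot\frac1{2\pi i}\int_{(2)}h(s)\Bigl(\frac{n^2}Y\Bigr)^s\sum_K\frac{g(K,s)}{|\Aut(K)|}Z_K(s,n)\,ds,
\]
where $h$ is an entry of $m^{4s}\mathbf w(1-s)G(s)$. Since $h(1)=0$, Lemma~\ref{red} places the reducible algebras in the error term.

The fields give the sum over $R$ in the proposition. Here $\Psi_R=0$ unless $R$ is maximal at $S$, and otherwise $\Psi_R(x)$ is the sum of the two integrals $\frac1{2\pi i}\int h(s)g(K,s)x^{1/2-s}ds$. Taking the line $\Re s=1/2$, or a line further right, gives the stated properties.

It remains to find how the coefficients of $Y$ and $Y^{5/6}$ depend on $n$. The mean of $\lambda_R(p)$ over forms modulo $p$ is $1/p$. Letting $Y\to\infty$ and using the count of irreducible forms under congruence conditions \cite[\S5.5]{BST} shows that the first coefficient is $C_1/n$. By \cite[\S6.2]{BST}, one of the $p+1$ hyperplanes above has second order density $p^{-1/3}$, and the others have second order density $1/p$. So $\lambda_R(p)$ has second order density $p^{-1/3}$, and the second coefficient is $C_2n^{-1/3}$. $\Box$

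\section{Dirichlet polynomials attached to cubic fields}

From now on $K$ is a cubic field, $X$ is large, and $T=X^\delta$ with $\delta>0$ small and fixed. Discriminants and lengths are at most $X^C$, and lists have at most $C$ entries, where $C$ is an arbitrary constant. We write $F\la G$ if, for all $C$ and $\epsilon>0$, we have $F\ll X^\epsilon G$ whenever $\delta$ is small enough in terms of $C$ and $\epsilon$. Implied constants may depend on $C,\epsilon,\delta$, and $S$. A quantity is \emph{negligible} if it is $O_A(X^{-A})$ for every $A$.

Let $\lambda_K$ be the \emph{completely multiplicative} function with $\lambda_K(p)=\lambda_{\OO_K}(p)$ for $p\notin S$ and $\lambda_K(p)=0$ for $p\in S$. Note that $|\lambda_K(p)|p^{-1/2}\le2/\sqrt5<1$. Fix a smooth $U\geq0$, supported in $(1/2,2)$, with $\sum_{j\ge0}U(x/2^j)=1$ for $x\ge1$.

A \emph{factor} consists of a length $N\ge1$ and a type $\theta$, which is either the constant function $1$ or the M\"obius function $\mu$. Suppressing the type from the notation, we put
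\[
P_K(M,s)=\sum_n\theta(n)\lambda_K(n)n^{-s}U(n/M),\qquad A_K(N)=\sup|P_K(M,s)|.
\]
The supremum is over $0<M\le N$, $1/2\le\Re s\le1$, and $|\Im s|\le T$. Thus $1\le A_K(N)\la N^{1/2}$. For a list $\bN=(N_1,\dots,N_J)$ of factors, we write $N=\prod N_i$ and $A_K(\bN)=\prod A_K(N_i)$. A prime, as in $A'_K$, means that $T$ is replaced by $T^2$. An estimate proved for all small $\delta$ applies equally to the primed quantities.

We say that a nonnegative function $F$ on cubic fields \emph{has length} $N$ if
\begin{equation}\label{len}
F(K)\le\int\Bigl|\sum_na_n\lambda_K(n)\Bigr|\,da\quad\text{for all }K,
\end{equation}
where $da$ is a measure of total mass $\la1$ on sequences that are supported on $\NN\cap[1,N]$ and satisfy $a_n\la n^{-1/2}$.

\begin{lemma}\label{lin}
{\rm(a)} If $c_n\la n^{-1/2}$, then $|\sum_{n\le N}c_n\lambda_K(n)|$ has length $N$.

{\rm(b)} The function $A_K(\bN)$ has length $8^JN$. The sequences in {\rm(\ref{len})} may be chosen so that, for all orders $R\subset\OO_K$, all $h\in\NN$, and $|t|\le2T$,
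\begin{equation}\label{rob}
\sum_{n\in\NN}a_{hn}\lambda_R(n)n^{it}\la\Bigl(\frac{\ct(R)}{h\,(h,\ct(R))}\Bigr)^{1/2}A'_K(4\bN).
\end{equation}
\end{lemma}

\begin{proof}
(a) Write each integer prime to $S$ as $ln$, with $l$ powerful, $n\in\NN$, and $(l,n)=1$. For each $l$, take the sequence $a_n=l^{1/2}c_{ln}$ on these $n$, and give it the mass $2^{\Omega(l)}l^{-1/2}$. The total mass is at most a power of $\log X$.

(b) Insert the dyadic partition of unity into $P_K(M,s)$, and apply Mellin inversion to $U(n/M)$. This gives
\[
A_K(N_i)\ll\sum_{M=2^j\le4N_i}\int_{-2T}^{2T}|P_K(M,\tfrac12+it)|\,dt,
\]
where the term $M=1$ absorbs the negligible tails. Multiply these bounds, and apply the construction in (a) to the Dirichlet convolution $c$ of the sequences $\theta_i(n)n^{-1/2-it_i}U(n/M_i)$.

To prove (\ref{rob}), we first show that, for $k$ prime to $S$,
\begin{equation}\label{rob2}
\sum_nc_{kn}\lambda_K(n)n^{it}\la k^{-1/2}A'_K(4\bN).
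\end{equation}
By M\"obius inversion, the indicator function of $k\mid n_1\cdots n_J$ equals $\sum_{k_i\mid n_i}\iota(k_1,\dots,k_J)$. Here $\iota\la1$, and $\iota$ vanishes unless every $k_i$ divides $k$ and $k$ divides $\prod k_i$. There are $\la1$ such tuples. Since $|\lambda_K(m)|\le m^{1/2}$, each contributes
\[
\la k^{-1/2}\prod_i\Bigl|\sum_m\theta_i(k_im)\lambda_K(m)m^{-1/2-it_i+it}U(k_im/M_i)\Bigr|.
\]
If $\theta_i=1$, the $i$th sum is at most $A'_K(4N_i)$. If $\theta_i=\mu$, its coefficients are $\mu(k_i)$ times the convolution of $\mu\lambda_K$ with the restriction of $\lambda_K$ to the integers composed of primes dividing $k_i$. So the sum is at most $A'_K(4N_i)\prod_{p\mid k_i}10$. This proves (\ref{rob2}).

Now the restriction of $\lambda_R$ to those $n\in\NN$ that are prime to $lh$ is a convolution $\gamma*\lambda_K$. The Euler factor of $\sum|\gamma(k)|k^{-1/2}$ is $1+O(1/p)$ if $p\nmid lh[\OO_K:R]$. It is $O(p^{1/2})$ if $p\mid\ct(R)$ and $p\nmid h$, and it is $O(1)$ at the remaining primes. Applying (\ref{rob2}) with $lhk$ in place of $k$, and summing over $k\ll N$, gives (\ref{rob}).
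\end{proof}

\begin{lemma}\label{afe}
For factors of type $1$, we have $A_K(N)\la A'_K(T^2|D_K|^{1/2})$.
\end{lemma}

\begin{proof}
We have $\sum\lambda_K(n)n^{-s}=L(s,\rho_K)E(s)$, where $E^{\pm1}$ is holomorphic and $\la1$ for $\Re s\ge1/2+1/\log X$. By Mellin inversion, it suffices to bound $L(s_0,\rho_K)$ for $\Re s_0=1/2+1/\log X$ and $|\Im s_0|\le2T$. The completed $L$-function satisfies
\[
\Lambda(s_0)=\frac1{2\pi i}\int_{(2)}\bigl(\Lambda(s_0+v)+\Lambda(1-s_0+v)\bigr)e^{v^2}\frac{dv}v.
\]
Divide by the conductor and gamma factors at $s_0$, and substitute $L(s,\rho_K)=E(s)^{-1}\sum_{M=2^j}P_K(M,s)$. Moving the line far to the right shows, by Stirling's formula, that the terms with $M>T^2|D_K|^{1/2}$ are negligible. Moving it to $\Re v=2/\log X$ gives the required bound for the other terms.
\end{proof}

\section{Large values}

Let $\KK$ be a set of pairwise nonisomorphic cubic fields with $|D_K|\le Z$.

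\begin{proposition}\label{lv}
Suppose that $F$ has length $N$ and that $F\ge V$ on $\KK$.

{\rm(a)} If $N\ge Z^4$, then $\#\KK\cdot V^2\la N$.

{\rm(b)} Fix $\eta>0$. Suppose that $F_0$ has length $N_0$ and that $F_0\ge V_0$ on $\KK$, where $X^\eta N_0^{1/4}\le V_0\le N_0^{1/2}$. Then, for any $N\geq1$,
\[
\#\KK\cdot V^2\la N+Z(NN_0)^{1/2}V_0^{-1}.
\]
\end{proposition}

\subsection{Positivity}

Let $b(n)$ be the matrix, indexed by $\KK\times\KK$, of the $n$th coefficients of the Artin $L$-functions $L(s,\rho_K\otimes\rho_{K'})$. Its entries are at most $d_4(n)$ in absolute value. We write $\circ$ for the entrywise product and $\preceq$ for the positive semidefinite order. By Schur's theorems, entrywise multiplication by a positive semidefinite matrix preserves $\preceq$, and increases operator norms by at most a factor equal to its largest diagonal entry.

Let $I_p$ and $\sigma_p$ be an inertia group and a Frobenius element at $p$ in a finite Galois extension containing all the fields in $\KK$. Let $\chi(g)$ be the real vector $({\rm tr}\,\rho_K(g))_K$. Let $\ell_j$ and $t_j$ be the averages of $\chi(g)$ and $\chi(g)\chi(g)^*$ over $g\in\sigma_p^jI_p$. Then $t_j\succeq\ell_j\ell_j^*$, the entries of $\ell_1$ are the numbers $\lambda_{\OO_K}(p)$, and entrywise
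\[
\sum_kb(p^k)x^k=\exp\Bigl(\sum_jt_jx^j/j\Bigr).
\]
So $b(n)$ is an entrywise polynomial in the $t_j$, with nonnegative coefficients and of degree at most $\Omega(n)$. Squaring the $L$-functions doubles each $t_j$. It follows that
\begin{equation}\label{psd}
b(n)\succeq0,\qquad \sum_{n_1n_2=n}b(n_1)\circ b(n_2)\preceq2^{\Omega(n)}b(n),
\end{equation}
and that $b(n)\succeq(\lambda_K(n)\lambda_{K'}(n))_{K,K'}$ for $n\in\NN$. Define
\[
B(M)=\sum_{n\le M}b(n),\qquad \Delta(M)=M^{-1/2}\|B(M)\|.
\]
Thus $\Delta(1)=\#\KK$, and $\Delta(M)=0$ for $M<1$.

\begin{lemma}\label{amp}
{\rm(a)} If $F$ has length $N$ and $F\ge V$ on $\KK$, then $V^2N^{-1/2}\Delta(M)\la\Delta(MN)$.

{\rm(b)} For every $N\ge1$, we have $\Delta(M)\la\Delta(MN)$.
\end{lemma}

\begin{proof}
Given $\epsilon$, choose $p_0$ so that $2^{\Omega(m)}\le X^\epsilon$ whenever $m\le X^C$ has no prime factor below $p_0$. Let $B_0$ be the part of $B(M)$ that comes from such $m$. Then $B(M)\preceq B_0\circ\sum_lb(l)$, where $l\le M$ runs over the integers composed of primes below $p_0$. Hence $\|B(M)\|\ll X^\epsilon\|B_0\|$.

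Suppose that a vector $v$ satisfies $vv^*\preceq\sum b(n)$, summed over the cubefree $n\le N$. Then (\ref{psd}) gives $B_0\circ vv^*\preceq O(X^{2\epsilon})B(MN)$. Therefore
\begin{equation}\label{diag}
\|B_0^{1/2}\,{\rm diag}(|v_K|)\|\ll X^\epsilon\|B(MN)\|^{1/2}.
\end{equation}

For (a), the Cauchy--Schwarz inequality allows us to take $v_K=\|a\|_2^{-1}\sum a_n\lambda_K(n)$, for any nonzero sequence $a$ in (\ref{len}). Multiply (\ref{diag}) by $\|a\|_2\la1$ and integrate over $a$. The resulting diagonal matrix has all its diagonal entries at least $V$. So $V\|B_0\|^{1/2}\la X^\epsilon\|B(MN)\|^{1/2}$, as required.

Part (b) is clear if $N\le T$. Otherwise, for each prime $p$, put $v_p=2\ell_1\circ\ell_1+\ell_2$. As $2b(p^2)=t_1\circ t_1+t_2$, we have $v_pv_p^*\preceq10\,b(p^2)$. The entry of $v_p$ at $K$ is $10,2,1,3$, or $0$, according as $p$ has splitting type $(111),(12),(3),(1^21)$, or $(1^3)$. So we may take $v=\frac14N^{-1/4}\sum_{p^2\le N}v_p$ in (\ref{diag}), and all its entries are $\gg N^{1/4}/\log X$.
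\end{proof}

\subsection{The dual sum}

\begin{lemma}\label{rs}
If $N\ge Z^2$, then $\Delta(N)\la N^{1/2}+\Delta(Z^4/N)$.
\end{lemma}

\begin{proof}
Let $w\ge0$ be smooth on $[0,\infty)$, equal to $1$ on $[0,1]$, and zero beyond $2$. Then $B(N)\preceq\sum_nb(n)w(n/TN)$, and the only pole of $\widetilde w$ is a simple pole at $0$.

The function $L(s)=L(s,\rho_K\otimes\rho_{K'})$ equals $\zeta_{K\otimes K'}\zeta/(\zeta_K\zeta_{K'})$. So $L(s)=q^{1/2-s}\gamma(s)L(1-s)$, where the conductor $q$ divides $(D_KD_{K'})^2$. The factor $\gamma$ depends only on the two signatures. It is holomorphic for $\Re s<1$, has modulus $1$ on $\Re s=1/2$, and vanishes at $0$, because complex conjugation fixes a nonzero vector of $\rho_K\otimes\rho_{K'}$. If $K\neq K'$, then $L(s)$ is entire: the representation has no trivial constituent, and subgroups of $S_3\times S_3$ are monomial.

For $K\ne K'$, apply Mellin inversion, move the line to $\Re s=-1$, and expand $L(1-s)$. The terms with $n>M_0=Z^4/N$ are negligible, as one sees by moving far to the left. Move the other terms to $\Re s=1/2$. Up to a negligible error, the $(K,K')$ entry of $\sum_nb(n)w(n/TN)$ is then
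\[
\frac1{2\pi i}\int_{(1/2)}\widetilde w(s)(TN)^sq^{1/2-s}\gamma(s)\sum_{n\le M_0}b(n)_{K,K'}\,n^{s-1}ds.
\]
Since $M_0\le N$, using this formula on the diagonal as well changes the matrix by $\la N$ in norm. Each $b(n)$ is positive semidefinite, so $\sum_{M/2<n\le M}b(n)n^{s-1}$ has norm $O(\Delta(M))$. By Lemma~\ref{amp}(b), the whole sum over $n\le M_0$ has norm $\la\Delta(M_0)$.

It remains to see that entrywise multiplication by $q^{-it}\gamma(\frac12+it)$ increases norms by a factor $\la1$. For $\gamma$, we split $\KK$ by signature. Next, $q=(D_KD_{K'})^2\prod p^{-e_p}$, where $p$ runs over the common prime divisors of $D_K$ and $D_{K'}$, and $e_p$ depends only on the two completions at $p$. The factor $|D_KD_{K'}|^{-2it}$ does not affect the norm. The remaining factor is
\[
\sum_{g\mid(D_K,D_{K'})}\mu^2(g)\prod_{p\mid g}(p^{ite_p}-1).
\]
For each $g$, divide the fields with $g\mid D_K$ into $\la1$ classes according to their completions at the primes dividing $g$. The product is constant, and $\la1$, on each pair of classes. Each field occurs for $\la1$ values of $g$, so the claim follows from the Cauchy--Schwarz inequality.
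\end{proof}

\subsection{Proof of Proposition~\ref{lv}}

Lemma~\ref{amp}(a) with $M=1$ gives $\#\KK\cdot V^2\la N^{1/2}\Delta(N)$. Part (a) now follows from Lemma~\ref{rs} and the bound $\#\KK\ll Z$.

For (b), let $G=V_0^2N_0^{-1/2}\ge X^{2\eta}$. By Lemmas~\ref{rs} and~\ref{amp}(a),
\begin{equation}\label{loop}
\Delta(M)\la M^{1/2}+G^{-1}\Delta(Z^4N_0/M)\qquad(M\ge Z^2).
\end{equation}
If $M\ge Z^2N_0^{1/2}$, then the last term is $\la G^{-1}\Delta(M)$ by Lemma~\ref{amp}(b), and it can be absorbed on the left. Thus $\Delta(M)\la M^{1/2}$ in this range. In particular, $\Delta(Z^2V_0^2)\la ZV_0$.

Now use (\ref{loop}) at $M_1=Z^2N_0/V_0^2$. We obtain
\[
\Delta(M_1)\la M_1^{1/2}+G^{-1}ZV_0=2M_1^{1/2}.
\]
So $\Delta(N)\la M_1^{1/2}$ for $N\le M_1$. For $N\ge M_1$ we have $Z^4/N\le M_1$, and Lemma~\ref{rs} gives $\Delta(N)\la N^{1/2}$. $\Box$

\section{Mixed moments}

For a list of factors $\bN$, define
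\[
\MM(Y;\bN)=\sum_{|D_K|\le Y}|D_K|^{-1/2}A_K(\bN)^2.
\]
This is nondecreasing in $Y$. In this section we prove the following estimate.

\begin{theorem}\label{mom}
Let $N_1\ge\dots\ge N_J$, and suppose that every factor of type $\mu$ has length at most $H$, where $H\ge1$. Then
\[
\MM(Y;\bN)\la H\bigl(Y^{1/2}+NN_2^{3/8}\bigr).
\]
If $J=1$, the second term is omitted.
\end{theorem}

\subsection{Passing to smaller discriminants}

\begin{proposition}\label{tr}
If $Y\ge N^2$, then $\MM(Y;\bN)\la Y^{1/2}+\MM'(N^4/Y;4\bN)$.
\end{proposition}

\begin{proof}
Fix one of the sequences $a$ in Lemma~\ref{lin}(b). Write $F_R^h=\sum_na_{hn}\lambda_R(n)$ and $F_K=F^1_{\OO_K}$. By Cauchy--Schwarz, it suffices to bound $\sum_{|D_K|\le Y}|D_K|^{-1/2}|F_K|^2$.

Let $\kappa_R$ be multiplicative on $\NN$, with $\kappa_R(p)=5+p^2$ if $p\mid\ct(R)$ and $\kappa_R(p)=5$ otherwise. Put
\begin{align*}
\PP_R&=\sum_{h\in\NN}|F_R^h|^2\prod_{p\mid h}\bigl(\kappa_R(p)-\lambda_R(p)^2\bigr)\\
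&=\sum_{g\in\NN}\kappa_R(g)\sum_{(n_1,n_2)=1}a_{gn_1}\overline{a_{gn_2}}\,\lambda_R(n_1n_2).
\end{align*}
Each number $\kappa_R(p)-\lambda_R(p)^2$ is at least $1$. If $R$ has prime index $p\notin S$ in $\OO_K$, then $R$ is primitive and $F_K=F_R^1+(\lambda_K(p)-\lambda_R(p))F_R^p$. Hence $|F_K|^2\le10\PP_R$.

Let $Y_1=T^2Y$. Consider the fields with $Z/2<|D_K|\le Z$, where $1\le Z\le Y$, and put $P=(Y_1/Z)^{1/2}\ge T$. Call such a field \emph{bad} if at least three quarters of the primes in $(P/2,P]$ are inert in it. For a bad field,
\[
\Bigl|P^{-1/2}\sum_{P/2<p\le P}\lambda_K(p)\Bigr|\gg P^{1/2}/\log X.
\]
Raise this to the least power $k\geq1$ with $P^k\ge Z^4$, which is bounded in terms of $C$ and $\delta$. Lemma~\ref{lin}(a) and Proposition~\ref{lv}(a) show that there are $\la1$ bad fields. They contribute $\la N\le Y^{1/2}$.

Every other field has $\gg P/\log X$ orders whose index is a prime in $(P/2,P]$. These orders satisfy $Y_1/8<|D_R|\le Y_1$. Choose $W\ge0$ with $W(x)=1$ for $1/8\le|x|\le1$. It now suffices to prove that
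\begin{equation}\label{goal}
\sum_R\PP_RW(D_R/Y_1)\la Y+Y^{1/2}\MM'(N^4/Y;4\bN).
\end{equation}

Take $\phi=1$ in Section 3. Multiplying a form by $j$ multiplies its discriminant by $j^4$, and does not change $\lambda_R(n)$ when $(n,j)=1$. So the left side of (\ref{goal}) equals
\[
\sum_{g\in\NN}\sum_{j\mid g}5^{\Omega(g/j)}j^2\sum_{(n_1,n_2)=1}a_{gn_1}\overline{a_{gn_2}}\;\CC(n_1n_2;Y_1/j^4).
\]
Apply Proposition~\ref{sumf}. Since $a_{gn_1}a_{gn_2}\la g^{-1}(n_1n_2)^{-1/2}$, the two main terms and the error term contribute
\[
\la Y+Y^{5/6}N^{1/3}+Y^{1/2}N\ll Y.
\]

In the dual sum we have $j^2n_1n_2\ll N^2$, so the orders with $|D_R|>N^4/Y$ are negligible. For the others, insert $\Psi_R(x)=\int\psi(t)x^{it}dt$ and truncate at $|t|=T$. Remove the condition $(n_1,n_2)=1$ by M\"obius inversion over $e\mid(n_1,n_2)$. The sums over $n_1/e$ and $n_2/e$ are then bounded by (\ref{rob}) with $h=ge$. The total is
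\[
\la Y^{1/2}\sum_{|D_R|\le N^4/Y}\frac{\ct(R)A'_K(4\bN)^2}{|D_R|^{1/2}}\sum_{\substack{g,e\in\NN\\ ge\ll N}}\frac{\lambda_R(e)^2}{ge\,(e,\ct(R))},
\]
where $K=R\otimes\Q$. As $\lambda_R(e)\la(e,\ct(R))$, the inner sum is $\la1$. Now (\ref{index}) gives (\ref{goal}).
\end{proof}

\subsection{Proof of Theorem~\ref{mom}}

Suppose first that $J=1$. For a factor of type $\mu$, the trivial bound suffices. For type $1$, Lemma~\ref{afe} gives $\MM(Y;N)\la\MM'(Y;N_0)$, where $N_0=T^2Y^{1/2}$. The trivial bound then shows that
\begin{equation}\label{kap}
\MM(Y;N)\la Y^\kappa\quad\text{for all }Y,N\ge1
\end{equation}
holds with $\kappa=1$.

Assume (\ref{kap}) for some $\kappa\ge1/2$. Put $Y_0=N_0^{8\kappa/(1+2\kappa)}\ge N_0^2$. By Proposition~\ref{tr},
\[
\MM(Y;N)\la\MM'(Y_0;N_0)\la Y_0^{1/2}+(N_0^4/Y_0)^\kappa\la Y^{2\kappa/(1+2\kappa)}.
\]
The iterates of $\kappa\mapsto2\kappa/(1+2\kappa)$ tend to $1/2$. Finitely many steps suffice for any given $\epsilon$, so the case $J=1$ follows.

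Now let $J\ge2$, and fix $\eta>0$. We claim that the number of fields with $|D_K|\le Z$ and $A_K(N_J)\ge X^\eta N_J^{3/8}$ is $\la Z^{1/2}N_J^{1/4}$. There are none unless $N_J\ge X^\eta$. In that case, let $k\ge1$ be least with $N_J^k\ge Z^2$. Apply Proposition~\ref{lv}(b) with $F_0=A_K(N_J)$, $V_0=N_J^{3/8}$, $F=F_0^k$, and $V=V_0^k$. The number of fields is
\[
\la N_J^{k/4}+ZN_J^{1/8-k/4}\ll Z^{1/2}N_J^{1/4},
\]
as claimed.

Let $\bN^-=(N_1,\dots,N_{J-1})$. We estimate the fields just counted trivially, in dyadic ranges of the discriminant. As $\eta$ is arbitrary, we obtain
\begin{equation}\label{peel}
\MM(Y;\bN)\la N_J^{3/4}\MM(Y;\bN^-)+NN_J^{1/4}.
\end{equation}
To prove the theorem we may assume that $Y\ge N^2N_2^{3/4}$. Then $N^4/Y\le N^2N_2^{-3/4}$. By (\ref{peel}) and induction on $J$,
\[
\MM'(N^4/Y;4\bN)\la HN_J^{3/4}\Bigl(NN_2^{-3/8}+\frac N{N_J}N_2^{3/8}\Bigr)+NN_J^{1/4}\ll HNN_2^{3/8}.
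\]
Proposition~\ref{tr} completes the induction. $\Box$

\section{The sieve, and proofs of Theorems~\ref{main}--\ref{lind}}

\subsection{A first moment}

\begin{proposition}\label{first}
Let $X^{1/5}\le Q\le X$ and $1\le Z\le Q$. Let $\bN$ and $H\le X$ be as in Theorem~\ref{mom}, with $N\le Q$. Then
\[
\sum_{|D_K|\le Z}|D_K|^{-1/2}A_K(\bN)\la HQ^{1/2}(ZQ^2)^{7/198}.
\]
\end{proposition}

\begin{proof}
By adding factors of type $1$, we may assume that $N=Q$ and $J\ge4$. Write $N_i=Q^{\nu_i}$, so that $\nu_1\ge\nu_2\ge\cdots$ and $\sum\nu_i=1$. At the cost of a power of $\log X$, we may restrict the sum to a set $\KK$ on which $|D_K|\asymp Q^z$ and $A_K(N_i)\asymp Q^{x_i}$ for every $i$. Here $0\le z\le1$. Put $x=\sum x_i$, and define $r$ by $\#\KK=HQ^{r+z/2}$.

If the proposition fails, there is a sequence of counterexamples with $X\to\infty$ and $\delta\to0$, along which $J$ is fixed and all these exponents converge. It therefore suffices to show that the limits satisfy
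\begin{equation}\label{target}
r+x\le\frac{113+7z}{198}.
\end{equation}
Since $A_K$ increases with $T$, our earlier estimates hold in the limit with no $\epsilon$. In particular, $0\le x_i\le\nu_i/2$.

For a list $I$ of indices, with repetitions allowed, let $\nu(I)$ and $x(I)$ be the corresponding sums. Put $\varphi(I)=0$ if $I$ has one entry. Otherwise put $\varphi(I)=\nu(I)+\frac38\nu'$, where $\nu'$ is the second largest of the $\nu_i$ in the list. Theorem~\ref{mom} gives
\begin{equation}\label{A}
r+2x(I)\le\max\{z/2,\varphi(I)\}.
\end{equation}
If $x(I_0)>\nu(I_0)/4$, then Proposition~\ref{lv}(b) gives
\begin{equation}\label{B}
r+\frac z2+2x(I)\le\max\Bigl\{\nu(I),\ z+\frac{\nu(I)+\nu(I_0)}2-x(I_0)\Bigr\}.
\end{equation}

\medskip\noindent\emph{Case 1: $z\le11/16$.}
Put $y=16z/11$. Among the indices with $\nu_i>0$, choose one for which $e=x_i/\nu_i$ is largest. Then $x\le e\le1/2$. We claim that $r+ye\le19y/32$.

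If $\nu_i\ge y/2$, this follows from (\ref{A}) with $I=(i)$. Otherwise let $I$ consist of $k=\lfloor y/(2\nu_i)\rfloor$ copies of $i$. Then $y/4\le k\nu_i\le y/2$ and $\varphi(I)\le k\nu_i+3y/32$. Hence
\[
r+ye\le\max\Bigl\{\frac{11y}{32},\,k\nu_i+\frac{3y}{32}\Bigr\}+\frac{y-2k\nu_i}2\le\frac{19y}{32}.
\]
So $r+x\le19y/32+(1-y)/2=1/2+3z/22$, which implies (\ref{target}).

\medskip\noindent\emph{Case 2: $z>11/16$ and $\nu_4\ge1/7$.}
Start with the two sets $\{1\}$ and $\{2,3\}$. Add the remaining indices in order, each to a set whose current sum $\nu$ is smallest. The resulting sets satisfy
\[
\varphi(I_1)+\varphi(I_2)\le1+\tfrac38(\nu_3+\nu_4)\le19/16.
\]
We check that each also satisfies $\varphi(I)\le11/16$. We may assume that $I$ is not a singleton. If $j$ is its last index, then $\nu(I)\le(1+\nu_j)/2$.
\begin{itemize}
\item If $I=\{2,3\}$, then $\varphi(I)\le\frac{19}{24}(1-\nu_4)\le\frac{19}{28}$.
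\item If $I=\{1,4\}$, then $\varphi(I)\le\min\{\frac{1+\nu_4}2,1-2\nu_4\}+\frac38\nu_4\le\frac{27}{40}$.
\item Otherwise, either $j\ge5$, or $I=\{2,3,4\}$ and $\nu_1\ge\nu_2+\nu_3$. In both cases $3\nu_3+2\nu_j\le1$. So $\nu_j\le\frac15$, and $\varphi(I)\le\frac{1+\nu_j}2+\frac{1-2\nu_j}8\le\frac{27}{40}$.
\end{itemize}
Adding (\ref{A}) for the two sets, and using $z\le1$, gives $r+x\le19/32$. This implies (\ref{target}) for $z>11/16$.

\medskip\noindent\emph{Case 3: $z>11/16$ and $\nu_4<1/7$.}
Start with $\{1\},\{2\},\{3\}$ and add the remaining indices in the same way. Each resulting set has $\varphi(I)\le\frac13+(\frac23+\frac38)\nu_4<\frac12$. The sum of the three values of $\varphi$ is at most $1+\frac98\nu_4<1+z/2$. So (\ref{A}) gives
\begin{equation}\label{three}
3r+2x\le1+z/2.
\end{equation}
Let $I_0$ be one of the three sets with $\nu(I_0)\le1/3$. Applying (\ref{A}) to the other two gives $x(I_0)\ge r+x-1/2$. If (\ref{target}) fails, this exceeds $1/12$. We may then use (\ref{B}), with $I$ containing every index twice. We find that
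\[
r+4x\le2-z/2\qquad\text{or}\qquad2r+5x\le5/3+z/2.
\]
Adding three times (\ref{three}) gives
\[
r+x\le\frac{5+z}{10}\qquad\text{or}\qquad r+x\le\frac{14+6z}{33}.
\]
As $z\le1$, each of these implies (\ref{target}).
\end{proof}

\subsection{Proofs of Theorems~\ref{main} and~\ref{local}}

Let $S$ contain the primes at which $\Sigma$ imposes a condition. Let $\phi$ be the indicator function of the rings that are maximal at $S$ and satisfy these conditions. Regard $W(|x|)$ as a function on $\R\setminus\{0\}$, restricted to the signs allowed by $\Sigma$. Multiplying (\ref{sieve}) over $p\notin S$ gives
\begin{equation}\label{start}
\sum_{K\in\Sigma}\frac{W(|D_K|/X)}{|\Aut(K)|}=\sum_{l\in\NN}\mu(l)\,\CC_1(X/l^2),\qquad
\CC_1(X)=\sum_{n\in\NN}\mu(n)\,\CC(n;X/n^2).
\end{equation}
We shall prove that
\begin{equation}\label{c1}
\CC_1(X)=aX+bX^{5/6}+O(X^{53/99+\epsilon})
\end{equation}
for certain constants $a$ and $b$. This then holds for all $X>0$, since $\CC_1$ vanishes near $0$, and it may be summed over $l$ in (\ref{start}). Removing the weight $1/|\Aut(K)|$ costs $O(X^{1/2})$, by \cite{Cohn}. Partial summation in \cite[Theorem~7]{BST} identifies the two constants. Thus (\ref{c1}) implies Theorem~\ref{local}, which contains Theorem~\ref{main}.

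Insert $\sum_{Q=2^j}U(n/Q)$ into $\CC_1(X)$. Only $Q\ll X^{1/2}$ occur. When $Q\le X^{1/3}$, apply Proposition~\ref{sumf}. Its main terms give
\[
C_1X\sum_{n\in\NN}\frac{\mu(n)}{n^3}+C_2X^{5/6}\sum_{n\in\NN}\frac{\mu(n)}{n^2}+O(X^{1/2}),
\]
and its error terms contribute $\la X^{1/2}$. The dual sum is negligible if $Q<X^{1/5}$, and otherwise it may be restricted to $|D_R|\le Z=TQ^4/X$. When $Q>X^{1/3}$, we keep the original sum, in which $|D_R|\le Z=TX/Q^2$.

In both ranges we have $Z\le TQ$ and $ZQ^2\le TX$, and what remains has the form
\begin{equation}\label{rest}
\frac{X^{1/2}}{Q^{1/2}}\sum_{|D_R|\le Z}|D_R|^{-1/2}\sum_{n\in\NN}\frac{\mu(n)\lambda_R(n)}{n^{1/2}}\,w_R(n/Q).
\end{equation}
The functions $w_R$ are supported in $[1/2,2]$, and their derivatives of each order are uniformly bounded.

For $R\subset\OO_K$, the coefficients $\mu(n)\lambda_R(n)$ on $\NN$ form a convolution $\gamma*(\mu\lambda_K)$, with $\sum_k|\gamma(k)|k^{-1/2}\la\ct(R)^{1/2}$. Indeed, only the primes dividing $[\OO_K:R]$ contribute to $\gamma$.

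Fix a large integer $J_0$, and let $H$ be the least power of $2$ with $H^{J_0}\ge2Q$. Put $\mu_H(n)=\mu(n)\sum_{2^j\le H}U(n/2^j)$, which agrees with $\mu(n)$ for $n\le H$. For $n\le2Q$, Heath-Brown's identity reads
\[
\mu(n)=\sum_{j=1}^{J_0}(-1)^{j-1}\binom{J_0}j\bigl(\mu_H^{*j}*1^{*(j-1)}\bigr)(n).
\]
Partition each variable dyadically by means of $U$, and separate the variables by Mellin inversion of $w_R$. The inner sum in (\ref{rest}) is then
\[
\la\ct(R)^{1/2}\sum_\bN A_K(\bN).
\]
Here $\bN$ runs over $\la1$ lists that do not depend on $R$. Each has fewer than $2J_0$ factors and total length $N\ll Q$, and its factors of type $\mu$ have length at most $H$.

Sum over the orders in each field by (\ref{index}), and apply Proposition~\ref{first} with $TQ$ in place of $Q$. We find that (\ref{rest}) is
\[
\la HX^{1/2}(ZQ^2)^{7/198}\la HX^{53/99}.
\]
Since $H\ll X^{1/J_0}$, we obtain (\ref{c1}) by choosing first $J_0$ large and then $\delta$ small. $\Box$

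\subsection{Proofs of Theorems~\ref{cont} and~\ref{lind}}

Multiply the sum in Theorem~\ref{main} by $X^{-s-1}$ and integrate over $X>0$. For $\Re s>1$, the result is $\widetilde W(s)\sum_{\pm D_K>0}|D_K|^{-s}$. By Theorem~\ref{main}, it continues to $\Re s>53/99$ with only the stated poles. For any given $s$, we may choose $W$ with $\widetilde W(s)\neq0$. This proves Theorem~\ref{cont}.

Now assume the Lindel\"of bound. By the Phragm\'en--Lindel\"of principle and the first step in the proof of Lemma~\ref{afe}, every factor of type $1$ has $A_K(N)\la1$. The factors of type $\mu$ in Proposition~\ref{first} can be divided into two lists, each of total length at most $(QH)^{1/2}$. By the Cauchy--Schwarz inequality and Theorem~\ref{mom}, the sum in that proposition is then $\la H^2Q^{1/2}$. Thus (\ref{rest}) is $\la H^2X^{1/2}$, and Theorem~\ref{lind} follows. $\Box$

\begin{thebibliography}{99}
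\bibitem{Ahl} V.~Ahlquist, Averages of Artin characters and their relation to the Davenport--Heilbronn theorem, arXiv:2610.01837.
\bibitem{BST} M.~Bhargava, A.~Shankar, and J.~Tsimerman, On the Davenport--Heilbronn theorems and second order terms, {\it Invent. Math.} {\bf 193} (2013).
\bibitem{BTT} M.~Bhargava, T.~Taniguchi, and F.~Thorne, Improved error estimates for the Davenport--Heilbronn theorems, {\it Math. Ann.} {\bf 389} (2024).
\bibitem{Cohn} H.~Cohn, The density of abelian cubic fields, {\it Proc. Amer. Math. Soc.} {\bf 5} (1954).
\bibitem{DW} B.~Datskovsky and D.~Wright, The adelic zeta function associated to the space of binary cubic forms II: Local theory, {\it J. Reine Angew. Math.} {\bf 367} (1986).
\bibitem{DH} H.~Davenport and H.~Heilbronn, On the density of discriminants of cubic fields II, {\it Proc. Roy. Soc. London Ser. A} {\bf 322} (1971).
\bibitem{DK} W.~Duke and E.~Kowalski, A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations, {\it Invent. Math.} {\bf 139} (2000).
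\bibitem{HB79} D.~R.~Heath-Brown, A large values estimate for Dirichlet polynomials, {\it J. London Math. Soc.} {\bf 20} (1979).
\bibitem{HB82} D.~R.~Heath-Brown, Prime numbers in short intervals and a generalized Vaughan identity, {\it Canad. J. Math.} {\bf 34} (1982).
\bibitem{HB95} D.~R.~Heath-Brown, A mean value estimate for real character sums, {\it Acta Arith.} {\bf 72} (1995).
\bibitem{Jut} M.~Jutila, Zero-density estimates for $L$-functions, {\it Acta Arith.} {\bf 32} (1977).
\bibitem{Li} X.~Li, Moments of quadratic twists of modular $L$-functions, {\it Invent. Math.} {\bf 237} (2024).
\bibitem{Liu} B.~Liu, Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis, arXiv:2610.26835.
\bibitem{Nak} J.~Nakagawa, On the relations among the class numbers of binary cubic forms, {\it Invent. Math.} {\bf 134} (1998).
\bibitem{OD} E.~O'Dorney, Composed varieties and reflection theorems of Ohno--Nakagawa type, arXiv:2111.09784.
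\bibitem{Ohno} Y.~Ohno, A conjecture on coincidence among the zeta functions associated with the space of binary cubic forms, {\it Amer. J. Math.} {\bf 119} (1997).
\bibitem{PT} A.~Pascadi and J.~Thorner, Large sieves for $\GL_n$ and applications, arXiv:2508.14888.
\bibitem{Rob} D.~Roberts, Density of cubic field discriminants, {\it Math. Comp.} {\bf 70} (2001).
\bibitem{SST} A.~Shankar, A.~S\"odergren, and N.~Templier, Central values of zeta functions of non-Galois cubic fields, arXiv:2107.10900.
\bibitem{Shi} T.~Shintani, On Dirichlet series whose coefficients are class numbers of integral binary cubic forms, {\it J. Math. Soc. Japan} {\bf 24} (1972).
\bibitem{TT} T.~Taniguchi and F.~Thorne, Secondary terms in counting functions for cubic fields, {\it Duke Math. J.} {\bf 162} (2013).
\bibitem{TT2} T.~Taniguchi and F.~Thorne, Orbital $L$-functions for the space of binary cubic forms, {\it Canad. J. Math.} {\bf 65} (2013).
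\bibitem{TZ} J.~Thorner and A.~Zaman, An unconditional $\GL_n$ large sieve, {\it Adv. Math.} {\bf 378} (2021).
\end{thebibliography}

\end{document}
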